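\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\wt{\widetilde}\def\ep{\varepsilon}\def\im{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\title[Persistent critical energies]{Persistent critical energies for multi-frequency quasiperiodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that Avila's acriticality theorem, on which the global theory of one-frequency Schr\"odinger operators rests, is false for three frequencies. There are a Diophantine frequency vector and an open set of analytic potentials such that, for each of these potentials, the absolutely continuous spectrum contains a set of critical energies of Hausdorff dimension one. At these energies the cocycle is neither almost reducible nor of positive Lyapunov exponent, and the localization length of the dual operator diverges.
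\end{abstract}
\maketitle

\section{Introduction}
Aubry duality \cite{AA} connects the quasiperiodic operator
\begin{equation}\label{H}
(H(x)\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n,\qquad x,\alpha\in\T^d,
\end{equation}
with the operator in $l^2(\Z^d)$ given by
\begin{equation}\label{dual}
(\wt H(\theta)\psi)_m=\sum_{m'\in\Z^d}\hat v_{m'}\psi_{m-m'}+2\cos2\pi(\theta+m\cdot\alpha)\psi_m .
\end{equation}
Absolutely continuous spectrum of \eqref{H} is expected to correspond to localization for \eqref{dual}. Jitomirskaya and Kachkovskiy \cite{JK} proved, for every $d$, that such localization follows from reducibility of the Schr\"odinger cocycle; an arithmetic version is in \cite{GY}. The problem is thus to decide how far the reducible regime extends.

For $d=1$ and analytic $v$ there is a complete answer. For Diophantine $\alpha$, almost every energy with zero Lyapunov exponent is reducible \cite{AK,AFK}. Avila \cite{Av1} divided the whole spectrum into subcritical, critical and supercritical energies. His main theorem states that, for \emph{every} irrational $\alpha$, a typical potential has no critical energies; such potentials are called acritical and form an open and dense set. Subcritical cocycles are almost reducible \cite{Av2,Av3}. This yields the spectral dichotomy: the spectrum of a typical operator is the disjoint union of two compact sets, one almost reducible and the other with positive Lyapunov exponent. For recent progress on localization at a fixed frequency, see \cite{CSZ,LWYZ}.

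Much less is known for several frequencies; see the survey \cite{FK}. Both regimes exist, at small \cite{Eli} and at large \cite{GSV} coupling. Bourgain \cite{B} showed that smallness cannot be taken independent of the frequency. These results leave open whether the two regimes typically exhaust the spectrum.

We prove that they do not (Theorem \ref{main}). For a Diophantine $\alpha\in\T^3$, critical energies occur for all potentials in an open set, and they form a set of full Hausdorff dimension. For comparison, even the critical almost Mathieu operator has spectrum of dimension at most $1/2$ \cite{JKr}.

The proof is a renormalization. A slow variable sweeps the rotation angle of the cocycle across three weak resonances, and the return map over one sweep is a cocycle of the same kind. The strengths of the resonances are unstable under this operation. However, each new strength is a sum of two interfering terms, and we correct all three at every step by selecting the energy. The potential never has to be adjusted.

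Passing to the monodromy of an adiabatic problem is an idea of Buslaev, Fedotov and Klopp \cite{BF,FKl}; compare also \cite{AK}. Lemma \ref{nf} is a variant of the embedding of \cite{YZ} combined with the elimination of nonresonant terms of \cite{HY}. The source of persistence is analogous to the blenders of Bonatti and D\'{\i}az \cite{BD}.

\section{Preliminaries: Lyapunov exponents, critical energies and duality}
We write $e(t)=e^{2\pi it}$. A vector $\alpha$ is \emph{Diophantine} if $\operatorname{dist}(k\cdot\alpha,\Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. Let $C^\omega_h$ be the Banach space of real functions on $\T^d$ with a bounded holomorphic extension to $|\im x|_\infty<h$. For an analytic cocycle $A$ over $x\mapsto x+\alpha$ and $\eta\in\R^d$, put
$$
L(A,\eta)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|A(x+i\eta+(n-1)\alpha)\cdots A(x+i\eta)\|\,dx .
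$$
For $A=S_{v,E}=\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$ we write $L(E,\eta)$. An energy with $L(E,0)=0$ belongs to the spectrum. Following \cite{Av1}, it is \emph{subcritical} if $L(E,\eta)=0$ for all small $\eta$, and \emph{critical} otherwise. The absolutely continuous spectrum $\Sigma_{ac}$ does not depend on $x$ and is the essential closure of $\{E:L(E,0)=0\}$ \cite{Si,LS}.

A cocycle is \emph{almost reducible} if it has analytic conjugates converging to a constant on a fixed strip. If its exponent vanishes, it is then subcritical.

\begin{prop}\label{decay}
Let $v\in C^\omega_h$. If $\wt H(\theta)\psi=E\psi$ with $\psi\ne0$ and $|\psi_m|\le Ce^{-2\pi\gamma|m|_1}$, then $L(E,\eta)=0$ for $|\eta|_\infty<\min(\gamma,h)$.
\end{prop}
\begin{proof}
Put $f(x)=\sum\psi_me(m\cdot x)$ and $g(x)=(f(x),e(-\theta)f(x-\alpha))$. Then $S_{v,E}\,g=e(\theta)g(\cdot+\alpha)$. On $\T^d+i\eta$ the vector $g$ is bounded and almost everywhere nonzero, so by recurrence its exponent is zero. The Oseledets theorem gives the claim.
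\end{proof}

We identify $\mathrm{SL}(2,\R)$ with $\mathrm{SU}(1,1)$, denote matrix units by $E_{pq}$, and put
$$\sigma_3=E_{11}-E_{22},\qquad R(t)=\exp(\pi it\sigma_3).$$
The \emph{system with generator} $F$ and frequency $\xi\in\R^4$ is $\dot X=F(z)X$, $\dot z=\xi$, where $z\in\T^4$. We use the classical KAM theorem in the following form \cite{DS}; see also \cite{Eli}.

\begin{prop}\label{kam}
For each $\tau$ there is $C$ with the following property. Let $0<\gamma<1/2$ and $|n\cdot\xi|\ge\gamma|n|^{-\tau}$ for $n\in\Z^4\setminus\{0\}$. Let $P(t,z)$ be holomorphic for $|t-1/2|<\gamma$, $|\im z|<\gamma$, be $\mathfrak{su}(1,1)$-valued for real arguments, and satisfy $|P|\le\gamma^C$. Then, for a positive measure set of real $t$, all solutions of the system with generator $\pi it\sigma_3+P$ are bounded.
\end{prop}

\section{Persistence of critical energies}
\begin{theorem}\label{main}
There exist a Diophantine $\alpha\in\T^3$ and a real trigonometric polynomial $v_*$ such that, for every $h>0$, all potentials $v$ in a neighborhood of $v_*$ in $C^\omega_h$ have the following property. There is a compact set $\mathcal K\subset\Sigma_{ac}$ of Hausdorff dimension one such that, for each $E\in\mathcal K$,
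\begin{enumerate}
\item $L(E,0)=0$;
\item there are arbitrarily small $\eta\in\R^3$ for which $L(\cdot,\eta)>0$ on a real neighborhood of $E$.
\end{enumerate}
In particular, all energies in $\mathcal K$ are critical.
\end{theorem}

\begin{cor}
For this $\alpha$, acritical potentials are not dense in any $C^\omega_h$, or among trigonometric polynomials of any sufficiently large degree. The spectral dichotomy fails on an open set: for $E\in\mathcal K$ the cocycle has zero exponent and is not almost reducible.
\end{cor}

Proposition \ref{decay} gives the following consequence for the dual operator on $\Z^3$.

\begin{cor}
Let $E\in\mathcal K$ and $\gamma>0$. There is a neighborhood of $E$ in which no operator $\wt H(\theta)$ has an eigenfunction that is $O(e^{-\gamma|m|})$. Thus, for every $v$ as above, exponential localization of the dual operator with a uniform rate fails on $\Sigma_{ac}$.
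\end{cor}

\begin{remark}
The set $\mathcal K$ carries a probability measure that gives mass at most $\ell\log^C(1/\ell)$ to every short interval of length $\ell$. We do not obtain positive Lebesgue measure. Our frequency is specially constructed, and we make no claim about typical frequencies or about $d=2$.
\end{remark}

The rest of the paper contains the proof of Theorem \ref{main}.

\section{Frequencies and model cocycles}
We choose constants $\ep,\delta,\kappa_0,b_0,b_{-1}$ in this order, each small in terms of the previous ones. The number $\ep$ is a quadratic irrational. Put
$$
\beta_*=\tfrac13+\ep,\qquad \mu_0=\beta_*,\quad\mu_1=1-\beta_*,\quad\mu_2=2\beta_*,
$$
$$
t_*=\tfrac12+2\ep,\qquad w_*=\tfrac16+2\ep,\qquad\rho_*(y)=t_*+w_*\cos2\pi y,
$$
and $\mathcal I=[t_*-\delta^2,t_*+\delta^2]$. The range of $\rho_*$ is $[\frac13,\frac23+4\ep]$. So $\mu_0$ lies just above its minimum, and $\mu_1<\mu_2$ lie just below its maximum.

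Let $b_0$ and $b_{-1}=b_{-2}$ be reciprocals of integers, and let $b_{j+1}=b_jb_{j-1}b_{j-2}$. At \emph{level} $j\ge0$ put
$$
N=N_j=(b_jb_{j-1})^{-2},\qquad a_0=b_j,\quad a_1=b_jb_{j-1}^2,\quad a_2=b_{j-2}/N,
$$
$$
g_0=a_2,\qquad g_1=a_0^2a_2,\qquad g_2=a_0a_2^2 .
$$
Primes refer to level $j+1$. Direct substitution, together with $b_{j-2}\ge b_jb_{j-1}$, gives
\begin{equation}\label{scales}
a_i'=g_i\sqrt N,\qquad Na_0a_1=1,\qquad a_1/a_0=b_{j-1}^2,\qquad N^{-4}\le g_i\le b_{j-2}/N .
\end{equation}
The ratio $\log N_{j+1}/\log N_j$ tends to the real root $1.83\ldots$ of $x^3=x^2+x+1$.

\begin{lemma}\label{freq}
Let $M_j=\lfloor\beta_*N_j\rfloor$. There are $T_j\in[N_j,N_j+3]$ and $\beta_j\in[0,1]$ such that, with $\nu_j=1/(T_jT_{j+1})$,
\begin{equation}\label{rec}
T_j=N_j+\nu_{j+1}+2\beta_{j+1},\qquad T_j\beta_j=M_j+\beta_{j+1}.
\end{equation}
Put $\omega_j=(1/T_j,\nu_j,\beta_j)$ and $\xi_j=(1,\omega_j)$. Then $|n\cdot\xi_j|\ge c\,(T_j|n|)^{-\tau}$ for all $j$ and $n\in\Z^4\setminus\{0\}$, where $\tau$ is absolute. In particular, $\alpha:=\omega_0$ is Diophantine.
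\end{lemma}
\begin{proof}
Read backwards, \eqref{rec} preserves the stated ranges, so a solution exists by compactness. It satisfies $|\beta_j-\beta_*|\le3/T_j$. We have $T_i\,n\cdot\xi_i=n'\cdot\xi_{i+1}$ under the automorphism
$$n=(l,k,m_1,m_2)\mapsto n'=(lN_i+k+m_2M_i,\ m_1,\ l,\ 2l+m_2)$$
of $\Z^4$. Let $n^{(i)}$, $i\ge j$, be the orbit of $n=n^{(j)}\neq 0$, and let $S_i$ be the value of $1+|k|+|m_1|+|m_2|$ at $n^{(i)}$. Let $J\ge j$ be minimal with $T_J\ge C_116^{J-j}S_j^2$, where $C_1=C_1(\ep)$ is large.

Suppose $|n^{(J+3)}\cdot\xi_{J+3}|\le1$. For $i\le J+2$ we get $|n^{(i)}\cdot\xi_i|\le1/T_i$, hence $|l|\le S_i$ and $S_{i+1}\le4S_i$. We also get $|l+m_2\beta_*|\le3S_i/T_i$. As $\beta_*$ is badly approximable, $l=m_2=0$ at the levels $J,J+1,J+2$. The formula for $n'$ then forces $n^{(J)}=0$, a contradiction.

Thus $|n\cdot\xi_j|\ge(T_j\cdots T_{J+2})^{-1}$. By the growth rate of $T_i$, this product is bounded by a constant times an absolute power of $T_J$. Minimality of $J$ gives $J=j$ or $T_{J-1}\le CS_j^4$, and the estimate follows.
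\end{proof}

Write points of $\T^3$ as $x=(y,x_1,x_2)$. To a \emph{mode} $e(ky+m_1x_1+m_2x_2)E_{pq}$ attach the further index $m_0=q-p-m_1-m_2$ and the weight
\begin{equation}\label{weight}
e^{\ep|k|}\prod_{i=0}^2(r/a_i)^{|m_i|},\qquad r\ge a_0 .
\end{equation}
Let $\|\cdot\|_r$ be the weighted $l^1$ norm of the Fourier coefficients. Indices add under multiplication, so this is a Banach algebra norm. For functions of $(s,x)\in\T^4$, modes have an extra factor $e(ls)$ and the same weight.

The meaning of the indices is as follows. For $c\in\C$ put
$$u_0=a_0e(c),\quad u_1=a_1e(c+x_1),\quad u_2=a_2e(c+x_2),\qquad u_i^*=a_i^2/u_i .$$
In $R(c)XR(-c)$, a mode of $X$ becomes $e(ky)\prod(u_i/a_i)^{m_i}E_{pq}$. We thus regard $X$ as a function of $(y,u)$; the original function corresponds to $c=0$. The norm $\|X\|_r$ bounds this function for real $y$ and $|u_i|,|u_i^*|\le r$. Conversely, by the Cauchy estimates, $\|X\|_r$ is at most a constant times the supremum over $|\im y|\le1$, $|u_i|,|u_i^*|\le2r$.

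A \emph{profile} consists of a real number $w$ with $|w-w_*|\le\delta$ and four functions $\zeta_0,\zeta_1^-,\zeta_1^+,\zeta_2$ of $(t,y)$. These are $1$-periodic in $y$, and holomorphic and bounded by $1/\ep$ for $|t-t_*|<2$, $|\im y|<2$. Put $\zeta^*(t,y)=\overline{\zeta(\bar t,\bar y)}$ and
$$U_i(\zeta)=I+\zeta u_iE_{12}+\zeta^*u_i^*E_{21},\qquad\rho^\circ=t+w\cos2\pi y,$$
\begin{equation}\label{model}
A_t^\circ=R(\rho^\circ)\,U_1(\zeta_1^+)\,U_2(\zeta_2)\,U_1(\zeta_1^-)\,U_0(\zeta_0).
\end{equation}
A \emph{$\kappa$-model} of level $j$ is a holomorphic family $A_t$, $|t-t_*|<1$, of cocycles over $\omega_j$, which is $\mathrm{SU}(1,1)$-valued for real arguments and satisfies $\|A_t-A_t^\circ\|_{100}\le\kappa$ for some profile. For real arguments put
\begin{equation}\label{fcirc}
\zeta_1=\zeta_1^-+\zeta_1^+,\qquad f^\circ=-\frac{e(\rho^\circ/2)\,\zeta_1\overline{\zeta_0}}{\pi\sin\pi\rho^\circ}.
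\end{equation}
The model is \emph{balanced} if the following hold for each $t\in\mathcal I$.
\begin{enumerate}
\item[(B1)] The functions $|\zeta_0|,|\zeta_1|,|\zeta_2|$ of $y\in\R$ are $1$-Lipschitz, with values in $[1/5,2]$.
\item[(B2)] We have $|f^\circ|\le1/2$ and $\big||\int f^\circ dy|-w_*\big|\le\delta/2$, and the values of $f^\circ$ lie in a sector with vertex $0$ and half-angle $0.76$.
\end{enumerate}

\section{The renormalization step}
We fix a level and drop the index $j$ from $T,\nu,\beta,\omega,\xi$.

\subsection{Removing nonresonant modes}
The \emph{frequency} of a mode on $\T^4$ is $\mu=l+k/T+m_1\nu+m_2\beta$. A diagonal mode is \emph{resonant} if $|\mu|<1/10$. A mode of the entry $(1,2)$ is resonant if $|\mu-t_*|<w_*+\ep/2$, and one of the entry $(2,1)$ if $-\mu$ satisfies this inequality.

\begin{lemma}\label{nf}
There is $\kappa_1=\kappa_1(\ep)>0$ with the following property. Let $T>1/\kappa_1$, $\det A=1$ and $\|A-R(\rho_*)\|_r<\kappa_1$. Then there are a traceless $F=\pi i\rho_*\sigma_3+D$ on $\T^4$ having only resonant modes, and $Z\colon\T^3\to\mathrm{SL}(2,\C)$, such that $Z(x+\omega)^{-1}A(x)Z(x)$ is the time-one map, from $s=0$, of the system with generator $F$ and frequency $\xi$. We have $\|D\|_r,\|Z-I\|_r\le1/100$. Both depend holomorphically on $A$, and take values in $\mathfrak{su}(1,1)$ and $\mathrm{SU}(1,1)$ if $A$ is $\mathrm{SU}(1,1)$-valued.
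\end{lemma}
\begin{proof}
Put $F_0=\pi i\rho_*\sigma_3$ and $\psi_s(x)=\int_0^s\rho_*(y+s'/T)\,ds'$, and write $A=R(\psi_1)e^X$ with $X$ small. Fix a real $\chi\in C_c^\infty(0,1)$ with integral $1$, and define
$$W(s,x+s\omega)=\chi(s)R(\psi_s(x))X(x)R(-\psi_s(x)),\qquad0\le s\le1 .$$
The generator $F_0+W$ has time-one map $A$. Two integrations by parts in $s$ give a factor $(1+|\mu|)^{-2}$ in the Fourier coefficients, so $\|W\|_r\le C\|X\|_r$.

Let $\partial=\xi\cdot\nabla$. We seek a nonresonant $Y$ and a resonant $D$ with
\begin{equation}\label{ift}
e^{-Y}(F_0+W)e^Y-e^{-Y}\partial e^Y=F_0+D,
\end{equation}
using the norm $\|Y\|_r+\|\partial Y\|_r+\|D\|_r$. The linearized equation is $\partial Y-[F_0,Y]+D=W$. On the entry $(1,2)$ the operator applied to $Y$ is $2\pi i(\mu-t_*-w_*\cos2\pi y)$. Multiplication by $w_*\cos2\pi y$ has norm at most $w_*\cosh\ep<w_*+\ep/4$. Hence the compression of this operator to nonresonant modes is invertible by a Neumann series. The entry $(2,1)$ is similar, and on the diagonal $|\mu|\ge1/10$. The resonant part of the equation then determines $D$.

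The inverse of the linearization thus has norm at most $C(\ep)$, and \eqref{ift} is solved by a contraction. It preserves the real structure. Take $Z=e^{Y(0,\cdot)}$.
\end{proof}

For the rest of the section, $A_t$ is a holomorphic family, $\mathrm{SU}(1,1)$-valued for real arguments, to which Lemma \ref{nf} applies for $|t-t_*|<\delta$, with a fixed $r\in[a_0,1]$. A $\kappa$-model is such a family with $r=\delta$, because then $\|A_t-R(\rho_*)\|_\delta\le C(\ep)\delta+\kappa$.

The three resonances are the characters
$$\ell_0=x_2,\qquad\ell_1=s-x_2,\qquad\ell_2=2x_2,$$
whose frequencies are $\tilde\mu_i=\mu_i+O(1/T)$. Give each mode a new index $m'\in\Z^3$ by
$$ls+m_2x_2=\sum m_i'\ell_i,\qquad\sum m_i'=q-p .$$

\begin{lemma}\label{wts}
If $T$ is large, the weight \eqref{weight} of a resonant mode is at least
\begin{equation}\label{gain}
e^{\ep|k|/2}\Big(\frac{a_0}{3a_1}\Big)^{|m_1|}\prod_{i=0}^2(r^3/g_i)^{|m_i'|}.
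\end{equation}
\end{lemma}
\begin{proof}
The weight is at least $e^{\ep|k|}(a_0/a_1)^{|m_1|}(r/a_0)^{|m_0+m_1|}(r/a_2)^{|m_2|}$. If $m_0'm_2'\ge0$, then $m_0',-m_1',m_2'$ are all nonnegative or all nonpositive, since $|q-p|\le1$. In that case
$$|m_2|=|m_0'|+|m_1'|+2|m_2'|,\qquad|m_0+m_1|=2|m_1'|+|m_2'|,$$
and \eqref{gain} follows.

Let $m_0'm_2'<0$. We have
$$l+m_2\beta=(q-p)(1-\beta)-m_0'(1-2\beta)+m_2'(3\beta-1).$$
For $q-p=1$ this number lies outside $(1-2\beta,1)$, and for $q=p$ outside $(-\beta,\beta)$; the case $q-p=-1$ is symmetric. Its distance to the resonant interval is therefore at least $c(\ep)|m'|$. Resonance forces $|k|+|m_1|\ge c(\ep)T|m'|$. Then $e^{\ep|k|/2}3^{|m_1|}\ge N^{4|m'|_1}$, and \eqref{scales} finishes the proof.
\end{proof}

\subsection{The leading coefficients}
Define the \emph{data} $\rho,f,\gamma_0,\gamma_1,\gamma_2$, which are functions of $(t,y)$, from the Fourier expansion of $F$ in $(s,x_1,x_2)$. In $F_{11}$, the coefficients of $1$ and $e(x_1)$ are $\pi i\rho$ and $\pi if/(2N)$. In $F_{12}$, the coefficient of $e(\ell_i)$ is $g_i\gamma_i$. The data are holomorphic and bounded by $C(r)$ for $|t-t_*|<\delta$, $|\im y|<\ep/2\pi$.

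Call the data \emph{$K$-good} if the following hold for all $t$ in an interval $\mathcal J\subset\mathcal I$ of length $1/K$.
\begin{enumerate}
\item[(G1)] $\|\rho(t,\cdot)-\rho_*\|_{C^2}\le\ep^2$ and $1/2\le\partial_t\rho\le2$.
\end{enumerate}
Then $\rho=\mu_i$ at exactly two points $y_i^-<y_i^+$ of $(1/4,5/4)$. Put
$$\lambda_i(t)=2\int_{y_i^-}^{y_i^+}\partial_t\rho\,dy\Big/\int_0^1\partial_t\rho\,dy,\qquad\lambda=(\lambda_0,\lambda_1,\lambda_2).$$
\begin{enumerate}
\item[(G2)] The points $\lambda,2\lambda,\dots,K\lambda$ are $\delta^3$-dense in $\T^3$.
\item[(G3)] The numbers $|\gamma_i(y_i^\pm)|$ lie in $[10^{-3},10]$ and, for each $i$, differ by at most $100(y_i^+-y_i^-)$.
\item[(G4)] $|f|\le1$, $\big||\int f\,dy|-w_*\big|\le\delta$, and the values of $f$ lie in a sector of half-angle $\pi/4$.
\end{enumerate}

\begin{lemma}\label{limit}
Take a sequence of $\kappa$-models with $\kappa,b_j,b_{j-1},b_{j-2}\to0$, whose profiles and data converge. For real arguments the limits satisfy $\rho=\rho^\circ$, $f=f^\circ$ and, at the points $y_0^\pm$, $y_1^\pm$, $y_2^\pm$ respectively,
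\begin{equation}\label{gam}
|\gamma_0|=|\zeta_2|,\qquad|\gamma_1|=\frac{|\zeta_0|^2|\zeta_2|}{|1-e(\beta_*)|^2},\qquad|\gamma_2|=\frac{|\zeta_0||\zeta_2|^2}{|1-e(\beta_*)|^2}.
\end{equation}
Consequently there are $\kappa_0,K$ such that every balanced $\kappa_0$-model with $b_j,b_{j-1},b_{j-2}\le\kappa_0$ has $K$-good data.
\end{lemma}
\begin{proof}
Expand $A,Z,F$ in monomials in $u_i,u_i^*$, never using both $u_i$ and $u_i^*$ in one monomial. By Montel's theorem, the coefficients converge along a subsequence. Since $u_iu_i^*=a_i^2\to0$ and the norms are bounded, passage to the limit respects products of formal series modulo the relations $u_iu_i^*=0$. By the Dyson series it also respects time-one maps.

Translation by $\omega$ becomes the rotation $(u_2,u_2^*)\mapsto(e(\beta_*)u_2,e(-\beta_*)u_2^*)$, with $y$ frozen. The limit of $F$ has only terms for which $l+m_2\beta_*$ is resonant. For fixed real $(t,y)$, the limit of $Z$ formally conjugates $A^\circ$ to the time-one map $\Psi$ of this limit. The constant term of the conjugacy is diagonal and unitary.

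Set $u_2=u_2^*=0$. Then $F$ is diagonal and independent of $s$, and $A^\circ$ and $\Psi$ have the same trace. The constant terms give $\rho=\rho^\circ$. The coefficients of $u_1u_0^*$ give $e(\rho/2)\zeta_1\overline{\zeta_0}=-\pi f\sin\pi\rho$, that is, $f=f^\circ$.

For \eqref{gam}, let matrices act on the ratio $\chi$ of the first coordinate to the second, and look for an invariant formal graph $\chi(u,u^*)$ without constant term. The equation for the coefficient $\chi_m$ of a monomial is
$$(e(m_2\beta_*-\rho)-1)\chi_m=\text{terms already determined}.$$
When the factor on the left first vanishes, the right side is an obstruction whose modulus is preserved by our conjugacy.

Keep only $u_2,u_0^*$. Then $A^\circ$ acts by $\chi\mapsto e(\rho)\big(\zeta_2u_2+\chi/(1+\overline{\zeta_0}u_0^*\chi)\big)$. At $\rho=\mu_0$ the obstruction belongs to $u_2$ and equals $\zeta_2$. At $\rho=\mu_2$ it belongs to $u_2^2u_0^*$ and equals $-\overline{\zeta_0}\zeta_2^2(e(-\beta_*)-1)^{-2}$.

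Now keep only $u_0,u_2^*$. The action is $\chi\mapsto e(\rho)\chi_1/(1+\overline{\zeta_2}u_2^*\chi_1)$, with $\chi_1=\chi+\zeta_0u_0$. At $\rho=\mu_1$ the obstruction belongs to $u_0^2u_2^*$ and equals $-\overline{\zeta_2}\zeta_0^2(1-e(-\beta_*))^{-2}$.

In either pair of variables the limit of $F$ has no quadratic term and only one linear term. So the corresponding obstructions for $\Psi$ are $\gamma_0,\gamma_2,\gamma_1$. This proves \eqref{gam}.

If the models are balanced, the limit satisfies (G1), (G3), (G4) on $\mathcal I$ with strict inequalities. We claim that the analytic functions $1,\lambda_0,\lambda_1,\lambda_2$ of $t$ are linearly independent. Continue a linear relation to smaller $t$. When $\max\rho^\circ$ reaches $\mu_2$, the derivative of $\lambda_2$ blows up while the other functions stay analytic, so $\lambda_2$ does not occur. Continuing further removes $\lambda_1$, and increasing $t$ removes $\lambda_0$.

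Hence $1,\lambda_0(t),\lambda_1(t),\lambda_2(t)$ are rationally independent for all but countably many $t$. By Kronecker's theorem, (G2) holds for some $K$ near such a $t$, also for nearby data. The last assertion follows by compactness.
\end{proof}

\subsection{The return map}
Conjugate the system with generator $F$ by $R(x_2)$. This conjugacy is defined up to sign. It multiplies $F_{12}$ by $e(-\ell_0)$ and $F_{21}$ by $e(\ell_0)$, and replaces $\rho$ by $\rho-\beta$. Let $A'$ be the return map of the new system to the section $y=1/4$, in the coordinates
$$y'=x_1,\qquad x_1'=\ell_1-\ell_0=s-2x_2,\qquad x_2'=\ell_2-\ell_0=x_2 .$$
The return time is $T$. By \eqref{rec}, $A'$ is a cocycle over $\omega_{j+1}$.

Given $\eta'=(\eta'_y,\eta_1',\eta_2')$, put $\sigma=\eta_1'+2\eta_2'$. Then
\begin{equation}\label{LE}
L(A',\eta')=T\,L(A,\eta),\qquad\eta=(-\sigma/T,\ \eta_y'-\sigma\nu,\ \eta_2'-\sigma\beta),
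\end{equation}
provided $|\eta|_\infty<\ep/2\pi$. Indeed, $L(A,\eta)$ is the exponent of $F$ on $\T^4+i(0,\eta)$. All frequencies of $F$ lie in $[-1,1]$, so $F$ is entire in the direction $\xi$. Solving the system over the imaginary time $i\sigma$ conjugates it to the system on $\T^4+i(0,\eta)+i\sigma\xi$. On this torus $y$ is real and $\im x'=\eta'$. Note that $|\eta|_\infty\le2|\eta'|_\infty$.

Call $t_0\in\mathcal I$ a \emph{center} if (G1) holds at $t_0$ and $T(\int\rho(t_0,y)\,dy-\beta)\in t_*+2\Z$. Evaluate the data at $t_0$, and define a new parameter and a phase by
$$t'=t_*+T(t-t_0)\textstyle\int\partial_t\rho\,dy,$$
$$\mathcal F(y)=\int_{1/4}^y\Big((t'-t_*)\frac{\partial_t\rho}{\int\partial_t\rho}+\frac{f\,e(y')+\bar f\,e(-y')}2\Big).$$
After a translation of $y'$ we may assume that $w':=\int f\,dy\ge0$.

\begin{lemma}\label{scatter}
Fix $r$, and let $b_{j-1},b_{j-2}\to0$. Uniformly in the family, the center and $|t'-t_*|<1$, the cocycle $A'$ differs by $o(1)$, in the norm $\|\cdot\|_{100}$ of level $j+1$, from the product \eqref{model} formed with $t',y',w'$ and
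\begin{equation}\label{amp}
\zeta_i^\pm=\frac{\gamma_i(y_i^\pm)}{|\partial_y\rho(y_i^\pm)|^{1/2}}\,e\big(\Phi_i(y_i^\pm)+\iota_i^\pm-\mathcal F(y_i^\pm)\big),\qquad\zeta_i=\zeta_i^-+\zeta_i^+ .
\end{equation}
Here $\Phi_i(y)=T\int_{1/4}^y(\tilde\mu_i-\rho)$, and $\iota_i^\pm\in\{1/8,-1/8\}$ are constants.
\end{lemma}
\begin{proof}
In this proof $u_i,u_i^*$ are the variables of level $j+1$. It suffices to prove uniform convergence for $|\im y'|\le1$, $|u_i|,|u_i^*|\le200$. We argue along a sequence on which all bounded quantities, and the $\Phi_i(y_i^\pm)$ modulo $1$, converge.

Use $y\in[1/4,5/4]$ as time, which multiplies the generator by $T$. Along an orbit $x_1=y'+o(1)$. By \eqref{scales} and Lemma \ref{wts}, the terms with $|m'|_1=n$ have total size $O(T(200r^{-3}N^{-1/2})^n)$. Their amplitudes obey the same bound on a fixed strip in $y$. We sort them by $n$.
\begin{itemize}
\item The terms with $n\ge3$ sum to $o(1)$.
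\item The terms with $n=2$ are diagonal and bounded. They contain a factor $e(T(\tilde\mu_i-\tilde\mu_k)y)$ with $i\ne k$, so they tend weakly to zero.
\item The terms with $n=0$ sum to $\pi i\sigma_3(T(\rho-\beta)+\partial_y\mathcal F)+o(1)$. Indeed, those with $|m_1|\ge2$ are $O(T(a_0a_1)^2)$ by \eqref{weight}.
\end{itemize}
Factor out the diagonal solution generated by the main part of the last item. It is bounded, with bounded inverse, and its final value is $R(t'+w'\cos2\pi y')$. The remaining generator is $W_0+W_1+W_2+V$, where $V$ is bounded and tends weakly to zero, and
$$W_i=\sqrt T\,\big(u_i\,p_i(y)\,e(\Phi_i)E_{12}+u_i^*\,\tilde p_i(y)\,e(-\Phi_i)E_{21}\big).$$
Since $a_1/a_0\to0$, we have $p_i\to\gamma_ie(-\mathcal F)$ and $\tilde p_i\to\bar\gamma_ie(\mathcal F)$ with all derivatives.

One of $|u_i|,|u_i^*|$ is at most $a_i'$, and $a_i'\sqrt N\le b_{j-2}\to0$. We move the corresponding term into $V$. Each $W_i$ is then a scalar function times a single nilpotent matrix unit.

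Split the time interval into six arcs, each containing one of the points $y_i^\pm$ in its interior. On an arc belonging to $i$, the phases $\Phi_k$ with $k\ne i$ are not stationary. Dividing $W_k$ by $\pm2\pi i\,\partial_y\Phi_k$ gives $Y_k=O(T^{-1/2})$ with $\partial_yY_k=W_k+o(1)$. Conjugation by $I+\sum_{k\ne i}Y_k$ removes these $W_k$. Up to $o(1)$, it creates only products of one $W$ and one $Y$. Such a product is bounded. It either vanishes or has a phase $\Phi_k-\Phi_{k'}$ with $k\neq k'$, and so it tends weakly to zero.

The generator is now $W_i+V$, with a new $V$ of the same type. By van der Corput's lemma and stationary phase, $\int^yW_i$ is bounded and converges almost everywhere to a step function. Its jump is the limit of $U_i(\zeta_i^\pm)-I$. Conjugation by $I+\int^yW_i$ removes $W_i$ and leaves a bounded generator tending weakly to zero. By the Arzel\`a--Ascoli theorem, the corresponding solutions tend to $I$.

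Thus the arc contributes $U_i(\zeta_i^\pm)+o(1)$. The points occur in the order
$$y_0^-<y_0^+<y_1^-<y_2^-<y_2^+<y_1^+,$$
and $U_i(\zeta_i^+)U_i(\zeta_i^-)=U_i(\zeta_i)+o(1)$. This gives \eqref{model}.
\end{proof}

\subsection{Selecting the parameter}
\begin{prop}\label{step}
Fix $r,K,\kappa$. If the data are $K$-good and $b_{j-1},b_{j-2}$ are small enough, then $A'$ is a balanced $\kappa$-model for at least $c(K)T$ centers in the middle half of $\mathcal J$. These centers are $1/T$-separated.
\end{prop}
\begin{proof}
By (G1), both $y_i^+-y_i^-$ and $|\partial_y\rho(y_i^\pm)|$ are of order $\ep^{1/2}$. Together with (G3), this shows that $c_i^\pm=|\gamma_i||\partial_y\rho|^{-1/2}(y_i^\pm)$ is of order $\ep^{-1/4}$, and that $c_i^+/c_i^-=1+O(\ep^{1/2})$. The implied constants here and in \eqref{merge} are absolute. By (G4), formula \eqref{amp} defines a profile.

Write $\zeta_i^\pm=c_i^\pm e(\phi_i^\pm-\mathcal F(y_i^\pm))$ and $\Delta_i=\phi_i^+-\phi_i^-$. Put $z_0=1/2$ and $z_1=z_2=1$. For $t'\in\mathcal I$ and real $y'$,
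\begin{equation}\label{merge}
\zeta_i=e(\phi_i^--\mathcal F(z_i))\big(c_i^-(1+e(\Delta_i))+O(\ep^{1/4})\big),
\end{equation}
with the same bound for the $y'$-derivative of the error.

Regard the $\Delta_i$ as free for the moment, and let $s_i=c_i^-|1+e(\Delta_i)|$. Choose $s_0=s_2=1$, and let $s_1$ run over $[1/4,1]$. Then (B1) holds, and $|f^\circ|<0.4$.

By \eqref{fcirc} and \eqref{merge}, the argument of $f^\circ$ is, up to a constant and $O(\ep^{1/4})$, equal to $2\pi(\frac12\mathcal F(5/4)-\mathcal F(1)+\mathcal F(1/2))$. The part depending on $y'$ is
$$\pi\operatorname{Re}\Big[e(y')\Big(\int_0^{1/2}f\,dy-\int_{1/2}^1f\,dy\Big)\Big].$$
By (G4) its modulus is at most $\pi\int|f|\le\pi\sqrt2(w_*+\delta)<0.745$. So $f^\circ$ takes values in a sector of half-angle $0.75$.

It follows that $|\int f^\circ|<w_*$ for $s_1=1/4$, and $|\int f^\circ|>0.7/\pi>w_*$ for $s_1=1$. Choose $\Delta_1$ in between so that $|\int f^\circ|=w_*$ at $t'=t_*$. As $\delta$ is small in terms of $\ep$, conditions (B1) and (B2) hold for all $t'\in\mathcal I$ and all $\Delta$ within $\delta^2$ of this target. They do not involve the $\phi_i^-$, and they are stable under an $o(1)$ change of the data.

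It remains to hit the target. Consecutive centers are between $1/T$ and $4/T$ apart. As a function of $t_0$, the actual $\Delta_i$ has derivative $-T\int_{y_i^-}^{y_i^+}\partial_t\rho\,dy+O(1)$. So from one center to the next, $\Delta$ changes by $-\lambda+o(1)$, while the data change by $o(1)$. By (G2), one of any $K$ consecutive centers has $\Delta$ within $\delta^2$ of the target. Lemma \ref{scatter} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}
Choose $b_0\le\kappa_0$ below the threshold of Proposition \ref{step} for $r=\delta$, $\kappa=\kappa_0/2$ and the $K$ of Lemma \ref{limit}. Then every balanced $\kappa_0$-model of level $j\ge1$ has at least $cT_j$ \emph{children}, which are balanced $\kappa_0/2$-models of level $j+1$.

\subsection{The potential}
Use the scales of level $0$, keep $b_0$ fixed, and let $b_{-1}=b_{-2}\to0$. Let $p(y)$ be the quadratic polynomial in $\rho_*(y)$ that equals $2\sin\pi\mu_0$, $2b_0^2\sin\pi\mu_1$ and $0$ when $\rho_*=\mu_0,\mu_1,\mu_2$, respectively. Consider the entire function
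\begin{multline*}
-2\cos\pi\rho_*(y)+\frac{2\pi w_*}N\sin(\pi\rho_*(y))\cos2\pi x_1\\
+2a_2\,p(y)\cos2\pi x_2+4g_2\sin(\pi\mu_2)\cos4\pi x_2 .
\end{multline*}
Let $v_*$ be a real trigonometric polynomial within $b_{-1}$ of it in $\|\cdot\|_{b_0}$. For $r=b_0=a_0$, the weight does not involve $m_0$.

Put $E=-2\pi(t-t_*)$, and define $\rho^\sharp(t,y)$ near $\rho_*(y)$ by $2\cos\pi\rho^\sharp=E+2\cos\pi\rho_*$. The matrix $\left(\begin{smallmatrix}2\cos\pi\rho^\sharp&-1\\1&0\end{smallmatrix}\right)$ is conjugate to $R(\rho^\sharp)$ by an analytic $B(t,y)$. Let $A_t=B(t,y+1/T)^{-1}S_{v_*,E}B(t,y)$. Then
$$A_t=(I+O(1/T))\,R(\rho^\sharp)\big(I+(v_*+2\cos\pi\rho_*)\,\mathcal N\big),$$
where $\mathcal N(t,y)$ is nilpotent and $|\mathcal N_{12}|=1/(2\sin\pi\rho^\sharp)$ for real arguments. Hence $\|A_t-R(\rho_*)\|_{b_0}\le C(\ep)(\delta+b_0)+o(1)$ for $|t-t_*|<\delta$, and Lemma \ref{nf} applies with $r=b_0$.

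The limits of the data are computed as in Lemma \ref{limit}, now with $u_0=u_0^*=b_0$ fixed. The trace gives $\rho=\rho^\sharp$ and, at $t=t_*$, gives $f=w_*$. At $t=t_*$, the obstructions at $\mu_0$ and $\mu_1$ are of first order in $u_2$ and $u_2^*$, and equal $p\,\mathcal N_{12}$. The obstruction at $\mu_2$ comes only from the last term of the potential, since $p$ vanishes there. All three give $|\gamma_i(y_i^\pm)|=1$.

So (G1), (G3), (G4) hold strictly near $t_*$. The proof of (G2) applies verbatim to $\rho^\sharp$. By compactness, the data are $K_0$-good for some $K_0$ and all small $b_{-1}$. Fix $b_{-1}$ so small that Proposition \ref{step} produces a balanced $\kappa_0/2$-model of level $1$. This fixes $\alpha$ and $v_*$.

\subsection{Perturbations of the potential}
Fix a sequence of successive children for $v_*$, together with their parameter changes and translations. For $0<\vartheta\le1$, let $\|\cdot\|_{r,\vartheta}$ be the norm whose weight is the $\vartheta$-th power of \eqref{weight}. Lemma \ref{nf} holds for these algebra norms with the same proof and constants.

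By \eqref{scales} and the smallness of the scales, \eqref{gain} is at least
$$\Big(e^{\ep|m_1|}\prod(100/a_i')^{|m_i'|}\Big)^{1.1}.$$
The expression in parentheses is the weight of the same mode at level $j+1$, with $r=100$. The return map solves a linear differential equation in the corresponding Banach algebra. Hence $A\mapsto A'$ is continuous near our family from $\|\cdot\|_{r,\vartheta}$ to $\|\cdot\|_{100,\vartheta'}$, with $\vartheta'=\min(1.1\vartheta,1)$, uniformly in the parameter.

Given $h>0$, choose $\vartheta$ so small that the level $0$ norm $\|\cdot\|_{b_0,\vartheta}$ is continuous on $C_h^\omega$. After finitely many steps the exponent becomes $1$. Thus, for all $v$ near $v_*$ in $C^\omega_h$, the same steps lead to a balanced $\kappa_0$-model. For these initial steps, \eqref{LE} holds for sufficiently small $\eta$. Fix such a $v$.

\subsection{The set $\mathcal K$}
Each descendant of this model determines a compact interval of energies, namely the preimage of $\mathcal I$ under the affine parameter changes. The interval of a child lies in the interior of that of its parent. Let $\mathcal K$ be the set of energies that lie in such an interval at every level.

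An interval $Q$ of level $j$ has at least $cT_j$ children. Their lengths are comparable to $|Q|/T_j$, and the gaps between them are at least $c|Q|/T_j$. Distribute mass equally among children. The resulting measure $\mathfrak m$ on $\mathcal K$ satisfies $\mathfrak m(Q)\le C^j|Q|$.

Take an interval of length $\ell$ with endpoints in $\mathcal K$, and let $Q$, of level $j$, be the smallest interval of the construction containing it. It meets at least two children of $Q$, hence at most $C\ell T_j/|Q|$ of them. Its mass is therefore at most $C^{j+1}\ell$. Since $\ell\le|Q|$, we have $j\le C\log\log(1/\ell)$ for small $\ell$. So the mass is at most $\ell\log^C(1/\ell)$, and $\mathcal K$ has Hausdorff dimension one.

\subsection{Criticality}
Models are uniformly bounded on the real torus. For $E\in\mathcal K$, \eqref{LE} gives $L(E,0)\le C/(T_0\cdots T_j)$ for all large $j$. This proves (1).

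For (2), take a descendant $A'$ of a large level $j+1$, and $t'\in\mathcal I$. Put $\eta'=(0,(1-2\beta)\sigma,\beta\sigma)$, where $\beta=\beta_j$ and $\sigma$ is determined by $e^{-2\pi\eta_1'}=10^4N'$. On $\T^3+i\eta'$ we have $|u_1u_0^*|=10^4$. Conjugating by a constant $R(c)$, we arrange $|u_1|=|u_0^*|=100$.

Since $1<\beta/(1-2\beta)<1.01$ and $a_0'\le(N')^{-1/4}$,
$$a_2'\le|u_2|\le Ca_0'a_2'(N')^{1.01}\le C(N')^{-1/5}.$$
Thus $u_0,u_1^*,u_2,u_2^*$ tend to zero as $j\to\infty$. Up to an error $\kappa_0+o(1)$, the cocycle is
$$R(\rho^\circ)\begin{pmatrix}1+z_1z_0&z_1\\z_0&1\end{pmatrix},\qquad z_1=\zeta_1u_1,\quad z_0=\overline{\zeta_0}u_0^*,$$
and $20\le|z_i|\le200$ by (B1). It preserves the cone $\{|X_2|\le|X_1|\}\subset\C^2$ and at least doubles $|X_1|$ there. Hence $L(A',\eta')>0$.

The vector corresponding to $\eta'$ at level $j$ is $(-\sigma/T_j,-\sigma\nu_j,0)$, which is $O(\log T_j/T_j)$. Each further application of \eqref{LE} at most doubles its size. We obtain $\eta^{(j)}=O(2^j\log T_j/T_j)\to0$ such that $L(E,\eta^{(j)})>0$ on every interval of level $j+1$. This proves (2).

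\subsection{Absolutely continuous spectrum}
It remains to show that every interval of a large level $j$ contains a positive measure set of energies with zero exponent.

In the proof of Proposition \ref{step}, replace the target for $\Delta_1$ by $1/2$. By \eqref{merge}, we obtain an $o(1)$-model of level $j+1$ with $|\zeta_0|,|\zeta_2|\le2$ and $f^\circ=O(\ep^{1/4})$ on $\mathcal I$. Apply Lemmas \ref{limit} and \ref{scatter} to it, at any center. The result is a family of level $j+2$ that is $o(1)$-close to a product \eqref{model} with amplitudes at most $1/\ep$ and with $w=O(\ep^{1/4})$. From now on the scales are those of level $j+2$.

For $|t-1/2|<\ep$ this family is $O(\ep^{1/4})$-close to $R(1/2)$ in $\|\cdot\|_\delta$. Repeat Lemma \ref{nf} with the constant $1/2$ in place of $\rho_*$, and with the resonance condition $|\mu-1/2|<1/10$ in the entry $(1,2)$. Its smallness threshold is then absolute, so it applies.

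A resonant off-diagonal mode now has either $|k|+|m_1|\ge cT$ or $|m_2|\ge1/(40\ep)$, because $\operatorname{dist}(1/2,\Z/3)=1/6$. Since $a_2\le1/N$, the off-diagonal part of the generator is $O(T^{-1/(40\ep)})$ on a fixed complex neighborhood of $\T^4$. As in Lemma \ref{limit}, the mean of its diagonal part is $\pi i(t+o(1))\sigma_3$. We take this mean to define a new parameter.

By Lemma \ref{freq}, the rest of the diagonal part is $\pi i(\xi\cdot\nabla\psi)\sigma_3$. Here $\psi$ is real for real arguments and is bounded by $T^{C_0}$ on a smaller fixed neighborhood, with $C_0$ absolute. Conjugate by $R(\psi)$. This conjugacy and its inverse are bounded on the $T^{-2C_0}$-neighborhood of the real domain.

For small $\ep$, Proposition \ref{kam} now applies, with $\gamma$ an absolute negative power of $T$. It gives zero exponent for a positive measure set of parameters and, by \eqref{LE}, of energies. Therefore $\mathcal K\subset\Sigma_{ac}$. \qed

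\begin{thebibliography}{99}
\bibitem{AA} Aubry~S., Andr\'e~G., {\it Analyticity breaking and Anderson localization in incommensurate lattices}, Ann. Israel Phys. Soc. 3 (1980), 133--164.
\bibitem{Av1} Avila~A., {\it Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015), 1--54.
\bibitem{Av2} Avila~A., {\it Almost reducibility and absolute continuity I}, arXiv:1006.0704.
\bibitem{Av3} Avila~A., {\it KAM, Lyapunov exponents, and the spectral dichotomy for one-frequency Schr\"odinger operators}, arXiv:2307.11071.
\bibitem{AFK} Avila~A., Fayad~B., Krikorian~R., {\it A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. 21 (2011), 1001--1019.
\bibitem{AK} Avila~A., Krikorian~R., {\it Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006), 911--940.
\bibitem{BD} Bonatti~C., D\'{\i}az~L., {\it Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996), 357--396.
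\bibitem{B} Bourgain~J., {\it On the spectrum of lattice Schr\"odinger operators with deterministic potential II}, J. Anal. Math. 88 (2002), 221--254.
\bibitem{BF} Buslaev~V., Fedotov~A., {\it The monodromization and Harper equation}, S\'eminaire \'Equations aux D\'eriv\'ees Partielles, \'Ecole Polytechnique, 1993--1994.
\bibitem{CSZ} Cao~H., Shi~Y., Zhang~Z., {\it Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators}, arXiv:2603.07180.
\bibitem{DS} Dinaburg~E., Sinai~Ya., {\it The one-dimensional Schr\"odinger equation with a quasiperiodic potential}, Funct. Anal. Appl. 9 (1975), 279--289.
\bibitem{Eli} Eliasson~L., {\it Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992), 447--482.
\bibitem{FK} Fayad~B., Krikorian~R., {\it Some questions around quasi-periodic dynamics}, Proc. ICM 2018, arXiv:1809.10375.
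\bibitem{FKl} Fedotov~A., Klopp~F., {\it Anderson transitions for a family of almost periodic Schr\"odinger equations in the adiabatic case}, Comm. Math. Phys. 227 (2002), 1--92.
\bibitem{GY} Ge~L., You~J., {\it Arithmetic version of Anderson localization via reducibility}, arXiv:2003.13946.
\bibitem{GSV} Goldstein~M., Schlag~W., Voda~M., {\it On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling}, Invent. Math. 217 (2019), 603--701.
\bibitem{HY} Hou~X., You~J., {\it Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012), 209--260.
\bibitem{JK} Jitomirskaya~S., Kachkovskiy~I., {\it $L^2$-reducibility and localization for quasiperiodic operators}, arXiv:1505.07149.
\bibitem{JKr} Jitomirskaya~S., Krasovsky~I., {\it Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum}, arXiv:1909.04429.
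\bibitem{LS} Last~Y., Simon~B., {\it Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999), 329--367.
\bibitem{LWYZ} Li~X., Wang~Z., You~J., Zhou~Q., {\it Transfer operators, canonical center dynamics, and spectral applications for long-range operators}, arXiv:2606.29154.
\bibitem{Si} Simon~B., {\it Kotani theory for one-dimensional stochastic Jacobi matrices}, Comm. Math. Phys. 89 (1983), 227--234.
\bibitem{YZ} You~J., Zhou~Q., {\it Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications}, Comm. Math. Phys. 323 (2013), 975--1005.
\end{thebibliography}
\end{document}
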